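\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{mainlem}[thm]{Main Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\SP}{\textup{\textsf{\#P}}}
\newcommand{\NP}{\textup{\textsf{NP}}}
\newcommand{\Cubic}{\textsc{CubicSum}}
\newcommand{\ZSum}{\textsc{ZetaSum}}
\newcommand{\ba}{\mathbf a}
\DeclareMathOperator{\sgp}{sp}
\newcommand{\problem}[4]{\medskip
\noindent\hskip1.5cm{\large #1} (\emph{#2})\par
\noindent\hskip1.5cm\textbf{Input:} #3\par
\noindent\hskip1.5cm\textbf{Output:} #4\par\medskip}

\title{Computing cubic exponential sums is hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hiary showed in 2011 that a quadratic exponential sum of length $N$ can be
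evaluated in time polynomial in $\log N$. We prove that for \emph{cubic sums in
one variable} the same task is \SP-hard under randomized reductions, even if an
additive error $\sqrt N$ is allowed. Hardness persists when the cubic coefficient
is at most $N^{-3+\delta}$, and the exponent $-3$ is best possible. We deduce that
\emph{truncations of the Riemann--Siegel sum} and values of the \emph{Hurwitz zeta
function} on the critical line are \SP-hard to compute in the same sense.
\end{abstract}

\maketitle

\section{Introduction}

Exponential sums with a polynomial phase are among the basic objects of analytic
number theory, and fast methods for computing the Riemann zeta function at large
height depend on evaluating them. Write $e(y)=e^{2\pi iy}$ and
\[
S(N;\alpha,\beta,\gamma)\,=\,\sum_{n=1}^{N}e(\alpha n+\beta n^2+\gamma n^3).
\]
This sum has $N$ terms, but $N$ has only about $\log N$ digits. When can the sum be
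computed in time polynomial in the length of its description?

For $\gamma=0$, Hiary~\cite{H1} gave such an algorithm. In the companion
paper~\cite{H2} he treated small nonzero $\gamma$, at the price of a precomputation
whose cost is a power of $N$. The complexity of the cubic case has remained open
since then; see \cite[\S1]{LB} for a recent discussion. We state it as follows.
All numbers are written in binary.

\problem{\Cubic}{Cubic Weyl sum}
{A positive integer $N$ and rational numbers $\alpha,\beta,\gamma$.}
{The sum $S(N;\alpha,\beta,\gamma)$, to within $\sqrt N$.}

\noindent
The permitted error is generous: $\sqrt N$ is the root mean square of the sum as
$\alpha$ varies.

\begin{thm}\label{t:cubic}
\Cubic{} is \SP-hard under randomized reductions, even for $\beta=0$.
\end{thm}

Thus Hiary's algorithm has no cubic analogue unless
$\mathsf P^{\SP}=\mathsf{BPP}$. By Toda's theorem~\cite{Toda}, this equality would
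collapse the polynomial hierarchy.

The cubic sums that arise from the zeta function have a very small leading
coefficient, so one may hope that they are easier. They are indeed easy when
$|\gamma|\le N^{-3}(\log N)^{O(1)}$: cut the range into $(\log N)^{O(1)}$ blocks,
expand the cubic factor on each block in a Taylor series, and apply the version
of~\cite{H1} with polynomial weights. Our second result shows that the exponent
$-3$ is the threshold.

\begin{thm}\label{t:small}
For every fixed $\delta>0$, \Cubic{} restricted to inputs with
$|\gamma|\le N^{-3+\delta}$ is \SP-hard under randomized reductions.
\end{thm}

The Riemann--Siegel formula expresses $\zeta(\frac12+it)$ through the sum of
$n^{-1/2-it}$ over $n\le\sqrt{t/2\pi}$. Our third result concerns the initial
segments of this sum.

\problem{\ZSum}{Truncated Riemann--Siegel sum}
{Positive integers $t$ and $U$ with $U\le\sqrt{t/2\pi}$.}
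{The sum $\sum_{n\le U}n^{-1/2-it}$, to within $t^{-1/6}$.}

\begin{thm}\label{t:zeta}
\ZSum{} is \SP-hard under randomized reductions, even for
$U\ge\frac13\sqrt{t/2\pi}$.
\end{thm}

\begin{cor}\label{c:hurwitz}
Given positive integers $t$ and $a$, computing the Hurwitz zeta value
$\zeta(\frac12+it,a)$ to within $t^{-1/6}$ is \SP-hard under randomized reductions.
\end{cor}

Finally, a single monomial is already hard, in every degree above two.

\begin{thm}\label{t:mono}
Fix $d\ge3$. Given a positive integer $U$ and a rational number $\theta$,
computing $\sum_{n\le U}e(\theta n^d)$ to within $1$ is \SP-hard under randomized
reductions.
\end{thm}

The main construction takes $\gamma=c/q$, where $q$ is a product of squares of
large primes. Poisson summation turns the cubic sum into a sum over frequencies
$k$. By the Chinese Remainder Theorem, the weight of $k$ is a product with one
factor for each prime $p$. This factor does two jobs. It vanishes when $k$ is a
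quadratic nonresidue modulo $p$, so that together the primes remove every small
frequency except the squares. At $k=z^2$ it equals $2\cos(2\pi\lambda_pz^3)$,
where we are essentially free to choose $\lambda_p$. Summing the product of these
cosines over $z$ counts the solutions of a partition problem.

\begin{rem}
Randomness is used only to choose the primes. Also, none of our theorems asserts
that $\zeta(\frac12+it)$ itself is hard to compute; see \S\ref{ss:zeta-itself}.
\end{rem}

\subsection*{Historical review}
The Riemann--Siegel formula computes $\zeta(\frac12+it)$ in $t^{1/2+o(1)}$
operations. Sch\"onhage and Heath-Brown lowered the exponent to $3/8$ and $1/3$
by cutting the main sum into blocks on which the phase is nearly a polynomial;
see~\cite{H2} for an account. With polynomials of degree $d$, one needs
$t^{1/(d+1)+o(1)}$ blocks. Hiary's algorithm for quadratic sums, later simplified
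by Kuznetsov~\cite{Kuz}, therefore gives the exponent $1/3$, and a cubic analogue
would lead to $1/4$. Using cubic sums with precomputation, Hiary~\cite{H2} reached
$4/13$. Transformation formulas for cubic sums were developed by Bombieri and
Iwaniec~\cite{BI} and by Hiary~\cite{H3}. Lewis and Brereton~\cite{LB} recently
used cubic sums to speed up computations in the range $10^{23}\le t\le10^{35}$.

The earlier hardness results known to us concern different sums. Cai, Chen, Lipton
and Lu~\cite{CCLL} showed that complete quadratic sums in \emph{many variables}
are tractable, while cubic ones are \SP-hard. Manders and Adleman~\cite{MA} proved
that it is \NP-complete to decide whether $n^2\equiv a\pmod b$ has a solution with
$1\le n<c$. This makes cubic sums in \emph{two variables} \NP-hard, because summing
$e(m(n^2-a)/b)$ over $m$ modulo $b$ detects the congruence. With one variable there
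is no auxiliary summation to impose a condition, and this is the difficulty that
we have to overcome. For Gauss sums over finite fields see van Dam and
Seroussi~\cite{vDS}. A recent randomized reduction from partition counting to
approximate point counting over finite fields is due to Maeda and Yano~\cite{MY}.

Several ingredients of our proof are classical. Encoding a partition problem by a
product of cosines is due to Plaisted~\cite{Pla}. Detecting squares by their
quadratic characters is the idea behind Heath-Brown's \emph{square
sieve}~\cite{HB}. Complete sums modulo $p^2$ are evaluated by the standard method
of stationary phase \cite[Ch.~12]{IK}. Lemma~\ref{l:chirp} is a form of the
reciprocity for Gauss sums that underlies the \emph{Talbot effect}~\cite{BK}.

\subsection*{Paper structure}
Section~\ref{s:notation} fixes conventions. In Section~\ref{s:setup} we state the
Main Lemma and derive Theorem~\ref{t:cubic} from it. The construction is given in
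Section~\ref{s:gadgets}, with two analytic lemmas deferred to
Section~\ref{s:lemmas}. Theorem~\ref{t:small} is proved in Section~\ref{s:small},
and the remaining results in Section~\ref{s:zeta}. Section~\ref{s:final} describes
what is left open.

\section{Basic definitions and notation}\label{s:notation}

\subsection{Reductions}
To compute a complex number \emph{to within $E$} is to output a number with
rational real and imaginary parts at distance at most $E$ from it. A problem is
\emph{\SP-hard under randomized reductions} if every function in \SP{} can be
computed, with probability at least $2/3$, by a randomized polynomial time
algorithm with access to an arbitrary oracle that solves the problem. All our
reductions still work when the permitted error is multiplied by a constant.

We use freely that $\exp$, $\log$, square roots and the constants $\pi$ and
$\Gamma(5/4)$ can be evaluated to polynomially many bits in polynomial time.

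\subsection{Poisson summation}
For a Schwartz function $f$, let $\widehat f(\xi)=\int f(y)e(-\xi y)\,dy$. For a
function $u$ on $\Z$ with period $Q$, let
\[
\widetilde u(k)\,=\,Q^{-1/2}\sum_{n\bmod Q}u(n)\,e(-kn/Q).
\]
Expanding $u$ in its finite Fourier series and applying Poisson summation to each
term gives
\begin{equation}\label{e:poisson}
\sum_{n\in\Z}u(n)f(n)\,=\,Q^{-1/2}\sum_{k\in\Z}\widetilde u(k)\,\widehat f(-k/Q).
\end{equation}
The Fourier transform of $\exp(-\pi y^2/X^2)$ is $X\exp(-\pi\xi^2X^2)$.

\subsection{Other notation}
We write $F\ll G$ for $F=O(G)$. Implied constants may depend on the fixed
parameters $\delta$, $d$ and $C$, and on nothing else. We put
\[
\kappa\,=\,\int_0^\infty\exp(-\pi y^4)\,dy\,=\,\pi^{-1/4}\,\Gamma(5/4)\,=\,0.68\ldots
\]

\section{The setup for \Cubic}\label{s:setup}

\subsection{Signed partitions}
For a vector of integers $\ba=(a_1,\dots,a_s)$, let
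\[
\sgp(\ba)\,=\,\#\bigl\{\sigma\in\{\pm1\}^s:\ \sigma_1a_1+\dots+\sigma_sa_s=0\bigr\}.
\]
Computing $\sgp(\ba)$ is \SP-hard. Indeed, counting the subsets of
$b_1,\dots,b_m$ with a prescribed sum $B$ is \SP-complete~\cite{Sim}, and that
number equals $\frac12\sgp\bigl(b_1,\dots,b_m,\sum b_j-2B\bigr)$.

A \emph{normalized instance} is a pair $(\ba,A)$ with the following properties:
\begin{enumerate}
\item $A$ is a product of distinct primes congruent to $2$ modulo $3$;
\item $|a_1|+\dots+|a_s|<A\le2^s$;
\item $s$ exceeds a sufficiently large constant.
\end{enumerate}
Every $\ba$ can be normalized in polynomial time. To obtain $A$, multiply the
primes $2,5,11,17,\dots$ until the product exceeds $\sum|a_i|$. By the prime number
theorem for progressions modulo $3$, the primes used are bounded by a constant
times the input length. Then append zeros to $\ba$ until (2) and (3) hold. Each
appended zero doubles $\sgp(\ba)$.

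The purpose of (1) is that $z\mapsto z^3$ permutes $\Z/A\Z$. Hence
\begin{equation}\label{e:cubes}
\sum_{z\bmod A}e(bz^3/A)\,=\,0\qquad\text{for all integers $b$ with }0<|b|<A.
\end{equation}

\subsection{Smoothed sums}
We work mostly with the sums
\[
\Theta(X;\beta,\gamma)\,=\,\sum_{n\in\Z}\exp(-\pi n^2/X^2)\,e(\beta n^2+\gamma n^3).
\]
They can be recovered from ordinary cubic sums with little loss of accuracy.

\begin{lemma}\label{l:smooth}
Let $X,\beta,\gamma$ be rational, with $X$ sufficiently large. Put
$L=\lceil\log_2X\rceil$ and $N=\lceil LX\rceil$. Given an oracle that returns
$S(N;\alpha,\beta,\pm\gamma)$ to within $E$ for rational $\alpha$, one can compute
$\Theta(X;\beta,\gamma)$ to within $4E+1$ in polynomial time.
\end{lemma}

The proof is in \S\ref{ss:smooth}. The heart of the paper is the next statement,
proved in Section~\ref{s:gadgets}.

\begin{mainlem}\label{l:main}
There is a randomized polynomial time algorithm which, given a normalized instance
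$(\ba,A)$, outputs with probability at least $2/3$ rational numbers $X$ and
$\gamma$ such that
\[
X\ge2^{s},\qquad \log X\ll s^4,\qquad X^{-3}\le\gamma<1,
\]
and
\begin{equation}\label{e:main}
\Theta(X;0,\gamma)\,=\,2^{29s}\sqrt X\,\bigl(\kappa\,\sgp(\ba)+O(2^{-s})\bigr).
\end{equation}
\end{mainlem}

\begin{proof}[Proof of Theorem~\ref{t:cubic}]
We allow the oracle an error $C\sqrt N$, where $C\ge1$ is any constant. Given a
normalized instance, take $X$ and $\gamma$ from the Main Lemma. By
Lemma~\ref{l:smooth}, queries with $\beta=0$ determine $\Theta(X;0,\gamma)$ with an
error
\[
4C\sqrt N+1\,\ll\,\sqrt{X\log X}\,\ll\,s^2\sqrt X.
\]
Divide by $\kappa\,2^{29s}\sqrt X$. By \eqref{e:main}, the result is
$\sgp(\ba)+O(2^{-s})$, and rounding gives $\sgp(\ba)$.
\end{proof}

\section{Gadget constructions}\label{s:gadgets}

Fix a normalized instance $(\ba,A)$, and put
\[
r=30s,\qquad K=2^{6s},\qquad x=2^{s^3},\qquad a_{s+1}=\dots=a_r=0.
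\]
The symbol $\sgp(\ba)$ continues to refer to $(a_1,\dots,a_s)$.

\subsection{The gadget for one prime}
For a prime $p\ge5$ and an integer $w$ not divisible by $p$, define
\[
B_{p,w}(k)\,=\,\frac1p\sum_{y\bmod p^2}e\!\left(\frac{w(y^3-3ky)}{p^2}\right).
\]

\begin{lemma}\label{l:gadget}
For all integers $k$ and $z$:
\begin{enumerate}
\item $|B_{p,w}(k)|\le2$;
\item $B_{p,w}(k)=0$ if $k$ is a quadratic nonresidue modulo $p$;
\item $B_{p,w}(z^2)=2\cos(4\pi wz^3/p^2)$ if $p\nmid z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $y=y_0+py_1$, where $y_0$ runs over any complete system of residues modulo
$p$, and $0\le y_1<p$. Then
\[
y^3-3ky\,\equiv\,y_0^3-3ky_0+3py_1(y_0^2-k)\pmod{p^2}.
\]
Since $p\nmid3w$, the sum over $y_1$ vanishes unless $y_0^2\equiv k\pmod p$, and
then it contributes a factor $p$. Therefore
\[
B_{p,w}(k)\,=\sum_{y_0:\ y_0^2\equiv k\ (\mathrm{mod}\ p)}
e\!\left(\frac{w(y_0^3-3ky_0)}{p^2}\right).
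\]
This proves (1) and (2). For (3), choose a residue system containing $z$ and $-z$.
At these two points, $y_0^3-3z^2y_0$ equals $-2z^3$ and $2z^3$.
\end{proof}

\subsection{Choosing the primes}
We call primes $p_1,\dots,p_r\in(x,2x]$ a \emph{sieving family} if they are
distinct, and if every integer $k$ with $|k|\le K^2$ that is not a perfect square
is a quadratic nonresidue modulo at least one of them. Negative integers count as
nonsquares.

\begin{lemma}\label{l:sieve}
For large $s$, a sieving family can be found with probability at least $2/3$ in
time polynomial in $s$.
\end{lemma}

The proof is in \S\ref{ss:sieve}. From now on we fix a sieving family.

\subsection{Coupling the gadgets}
Put $q=p_1^2\cdots p_r^2$. Of two consecutive integers, at least one is not
divisible by $p_i$. So we can choose integers $w_i$ with $p_i\nmid w_i$ and
\begin{equation}\label{e:w}
\left|\frac{2w_i}{p_i^2}-\frac{a_i}{A}\right|\,\le\,\frac{2}{p_i^2}\qquad(1\le i\le r).
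\end{equation}
Define integers $v_i$ and $c_i$ by the congruences
\[
v_i\cdot\frac{q}{p_i^2}\,\equiv\,1,\qquad 27w_i^2\,c_i\,\equiv\,v_i^3\pmod{p_i^2}.
\]
Neither is divisible by $p_i$. The output of the reduction is
\begin{equation}\label{e:output}
X=\frac qK\,,\qquad \gamma=\text{the fractional part of }\ \sum_{i=1}^r\frac{c_i}{p_i^2}\,.
\end{equation}

\begin{lemma}\label{l:coupling}
The function $u(n)=e(\gamma n^3)$ has period $q$, and
$\widetilde u(k)=\prod_{i=1}^rB_{p_i,w_i}(k)$.
\end{lemma}

\begin{proof}
Periodicity holds because $q\gamma\in\Z$. By the choice of the $v_i$, we have
$1/q\equiv\sum_iv_i/p_i^2\pmod1$. The Chinese Remainder Theorem now gives
\[
\widetilde u(k)\,=\,\prod_{i=1}^r\ \frac1{p_i}\sum_{n\bmod p_i^2}
e\!\left(\frac{c_in^3-v_ikn}{p_i^2}\right).
\]
In the $i$-th factor, make the invertible substitution
$n\equiv3w_iv_i^{-1}y\pmod{p_i^2}$. The numerator becomes $w_i(y^3-3ky)$ modulo
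$p_i^2$.
\end{proof}

\subsection{Proof of Main Lemma~\ref{l:main}}
Once the primes are chosen, the numbers \eqref{e:output} are computed in polynomial
time. We have $x^{2r}<q\le(2x)^{2r}$. Hence $X\ge K\ge 2^s$ and $\log X\ll s^4$.
The denominator of $\gamma$ is exactly $q$, so $\gamma\ge1/q=1/(KX)\ge X^{-3}$.

It remains to prove \eqref{e:main}. By \eqref{e:poisson} and the relation $q=KX$,
\begin{equation}\label{e:dual}
\Theta(X;0,\gamma)\,=\,\sqrt{X/K}\cdot T,\qquad\text{where}\quad
T\,=\,\sum_{k\in\Z}\widetilde u(k)\exp(-\pi k^2/K^2).
\end{equation}
We evaluate $T$ in three steps.

\smallskip\noindent\textbf{\emph{Step 1}: Only the squares matter.}
By Lemmas~\ref{l:gadget}(1) and~\ref{l:coupling}, we have $|\widetilde u(k)|\le2^r$
for all $k$. So the term $k=0$ and the terms with $|k|>K^2$ contribute $O(2^r)$ in
total. If $|k|\le K^2$ and $k$ is not a square, then $\widetilde u(k)=0$ by
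Lemma~\ref{l:gadget}(2) and the definition of a sieving family. Thus
\[
T\,=\,\sum_{z=1}^{K}\widetilde u(z^2)\exp(-\pi z^4/K^2)+O(2^r).
\]

\smallskip\noindent\textbf{\emph{Step 2}: The weight of a square.}
Let $1\le z\le K$. Since $p_i>x>K$, no $p_i$ divides $z$. By
Lemma~\ref{l:gadget}(3) and \eqref{e:w},
\[
\widetilde u(z^2)\,=\,\prod_{i=1}^r2\cos\frac{4\pi w_iz^3}{p_i^2}
\,=\,\prod_{i=1}^r2\cos\frac{2\pi a_iz^3}{A}+O\!\left(\frac{2^r\,rK^3}{x^2}\right).
\]
As $rK^4\le x^2$, these errors add up to $O(2^r)$ when summed over $z$. For
$\sigma\in\{\pm1\}^r$, put $b_\sigma=\sum_i\sigma_ia_i$. Expanding the product of
cosines, we obtain
\[
T\,=\sum_{\sigma\in\{\pm1\}^r}T_\sigma+O(2^r),\qquad\text{where}\quad
T_\sigma\,=\,\sum_{z=1}^{K}\exp(-\pi z^4/K^2)\,e(b_\sigma z^3/A).
\]

\smallskip\noindent\textbf{\emph{Step 3}: Counting partitions.}
Suppose $b_\sigma\ne0$. Then $0<|b_\sigma|<A$, so by \eqref{e:cubes} every partial
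sum of $e(b_\sigma z^3/A)$ has absolute value at most $A$. The weights
$\exp(-\pi z^4/K^2)$ are decreasing and lie in $(0,1]$. Partial summation gives
$|T_\sigma|\le A$.

Suppose $b_\sigma=0$. Comparison with an integral gives
$T_\sigma=\kappa\sqrt K+O(1)$. There are exactly $2^{r-s}\sgp(\ba)$ such $\sigma$,
since the last $r-s$ signs are free.

\smallskip
Altogether, $T=2^{r-s}\kappa\sqrt K\,\sgp(\ba)+O(2^rA)$. Substituting into
\eqref{e:dual}, we get
\[
\Theta(X;0,\gamma)\,=\,2^{r-s}\sqrt X\,\Bigl(\kappa\,\sgp(\ba)+O\bigl(2^sA/\sqrt K\bigr)\Bigr).
\]
This is \eqref{e:main}, because $r-s=29s$, $A\le2^s$ and $\sqrt K=2^{3s}$. \qed

\section{Proof of lemmas}\label{s:lemmas}

\subsection{Proof of Lemma~\ref{l:smooth}}\label{ss:smooth}
Put $g(y)=\exp(-\pi y^2/X^2)$ and $H=2N+1$, so that $X\le H\le3LX$. By Poisson
summation, the periodization $G(n)=\sum_{j\in\Z}g(n+jH)$ satisfies
\[
G(n)\,=\,\sum_{h\in\Z}\rho_h\,e(hn/H),\qquad\text{where}\quad
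\rho_h=\frac XH\exp(-\pi h^2X^2/H^2).
\]
The $\rho_h$ are positive, and $\sum_h\rho_h=G(0)\le\sum_j\exp(-\pi j^2)<2$.
Comparison with integrals gives two tail bounds:
\[
\sum_{|n|>N}g(n)\,\ll\,X\exp(-\pi L^2),\qquad
\sum_{|h|>3L^2}\rho_h\,\ll\,\exp(-\pi L^2).
\]
Since $\sum_{|n|\le N}\bigl(G(n)-g(n)\bigr)=\sum_{|n|>N}g(n)$, the first bound shows
that
\[
\Theta(X;\beta,\gamma)\,=\sum_{|n|\le N}G(n)\,e(\beta n^2+\gamma n^3)
+O\bigl(X\exp(-\pi L^2)\bigr).
\]
Insert the Fourier series of $G$, and use the second bound to truncate it. As
$H\exp(-\pi L^2)\to0$ when $X\to\infty$, we find
\[
\Theta(X;\beta,\gamma)\,=\sum_{|h|\le3L^2}\rho_h
\Bigl(1+S\bigl(N;\tfrac hH,\beta,\gamma\bigr)+S\bigl(N;-\tfrac hH,\beta,-\gamma\bigr)\Bigr)+o(1).
\]
The right side takes $O(L^2)$ oracle calls, whose errors contribute at most
$2E\sum_h\rho_h\le4E$. Computing the $\rho_h$ to $O(L)$ bits makes the remaining
errors smaller than $1$. \qed

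\subsection{Proof of Lemma~\ref{l:sieve}}\label{ss:sieve}
We use the following classical unconditional estimate \cite[Theorem~11.16]{MV}.
There is an absolute constant $c>0$ such that, for every nonprincipal Dirichlet
character $\chi$ of modulus at most $\exp(2c\sqrt{\log y})$,
\begin{equation}\label{e:page}
\sum_{n\le y}\chi(n)\Lambda(n)\,=\,-\frac{y^b}{b}+O\bigl(y\exp(-c\sqrt{\log y})\bigr).
\end{equation}
Here $b\in(0,1)$ is the exceptional real zero of the $L$-function of $\chi$. If
there is no exceptional zero, the term $-y^b/b$ is omitted. Its sign is favorable
for us, so we never need to know which case occurs.

Let $k$ be a nonsquare with $|k|\le K^2=2^{12s}$. The Kronecker symbol
$\chi=\bigl(\frac{4k}{\cdot}\bigr)$ is a real nonprincipal character modulo $4|k|$.
On primes $p>x$ it equals the Legendre symbol $\bigl(\frac kp\bigr)=\pm1$. Since
$\log(4|k|)\ll s$ and $\sqrt{\log x}\gg s^{3/2}$, we may apply \eqref{e:page} with
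$y=x$ and with $y=2x$. Subtracting, we get
\[
\sum_{x<n\le2x}\chi(n)\Lambda(n)\,\le\,o(x),
\]
uniformly in $k$ as $s\to\infty$. Proper prime powers contribute $o(x)$, and
$\log p=\log x+O(1)$ on $(x,2x]$. Hence $\sum_{x<p\le2x}\chi(p)\le o(x/\log x)$. The
interval contains $(1+o(1))\,x/\log x$ primes. So for large $s$, the integer $k$ is
a nonresidue modulo at least a third of them.

Now choose $p_1,\dots,p_r$ independently and uniformly among the primes in
$(x,2x]$. We have $(3/2)^{30}>2^{17}$. So the probability that some nonsquare $k$
with $|k|\le K^2$ is a residue modulo every $p_i$ is at most
\[
2\cdot2^{12s}\cdot(2/3)^{30s}\,\le\,2^{1-5s}.
\]
The probability that two of the primes coincide is $O(r^2\log x/x)=o(1)$.

To sample the primes, draw uniform integers from $(x,2x]$ and test them for
primality~\cite{AKS}. Each draw succeeds with probability $\gg s^{-3}$, so $s^5$
draws produce $r$ primes with probability $1-o(1)$. \qed

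\section{Small cubic coefficients}\label{s:small}

To shrink the cubic coefficient, we stretch the variable by a large factor $M$ and
add a quadratic phase. On a slowly varying function, this phase has the effect of
sampling at the multiples of $M$.

\begin{lemma}\label{l:chirp}
Let $X\ge1$ and $|\gamma|\le1$, and let $M$ be an even positive integer. Then
\[
\Theta\Bigl(MX;\frac1{2M},\frac{\gamma}{M^3}\Bigr)\,=\,
e(1/8)\sqrt M\,\Bigl(\Theta(X;0,\gamma)+O(X^9/M)\Bigr).
\]
\end{lemma}

\begin{proof}
Put $\varphi(y)=\exp(-\pi y^2/X^2)\,e(\gamma y^3)$ and $u(n)=e(n^2/2M)$. The left
side is $\sum_nu(n)\varphi(n/M)$. Since $M$ is even, $u$ has period $M$, and Gauss's
evaluation gives $\sum_{n\bmod M}u(n)=e(1/8)\sqrt M$. Completing the square, we get
$\widetilde u(k)=e(1/8)\,e(-k^2/2M)$. By \eqref{e:poisson},
\[
\sum_{n\in\Z}u(n)\varphi(n/M)\,=\,e(1/8)\sqrt M\,\sum_{k\in\Z}e(-k^2/2M)\,\widehat\varphi(-k).
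\]
On the other hand, $\Theta(X;0,\gamma)=\sum_n\varphi(n)=\sum_k\widehat\varphi(-k)$.
The two sums over $k$ differ by at most
$\frac\pi M\sum_kk^2|\widehat\varphi(k)|$.

Direct differentiation gives $\varphi^{(4)}(y)\ll(1+y^8)\exp(-\pi y^2/X^2)$. So
$\|\varphi^{(4)}\|_1\ll X^9$, and $\widehat\varphi(k)\ll X^9k^{-4}$ for $k\ne0$. The
difference is therefore $O(X^9/M)$.
\end{proof}

Theorem~\ref{t:small} is contained in the following statement. The lower bound on
$|\gamma|$ will be needed in the next section.

\begin{prop}\label{p:small}
Fix $\delta>0$ and $C\ge1$. Computing $S(N;\alpha,\beta,\gamma)$ to within
$C\sqrt N$, for inputs with $N^{-3}\le|\gamma|\le N^{-3+\delta}$, is \SP-hard under
randomized reductions.
\end{prop}

\begin{proof}
Fix an integer $D\ge\max\{10,4/\delta\}$. Given a normalized instance, take $X$ and
$\gamma$ from the Main Lemma, and put
\[
M=2\lceil X\rceil^D,\qquad Y=MX,\qquad \gamma'=\gamma/M^3,\qquad
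N=\bigl\lceil Y\lceil\log_2Y\rceil\bigr\rceil.
\]
We have $\log Y\ll\log X$. Hence $X\le N/M\le X^{4/3}$ for large $s$, and
\[
1\,\le\,\gamma X^3\,\le\,\gamma'N^3\,\le\,X^4\,\le\,M^\delta\,\le\,N^\delta.
\]
So the oracle accepts every query of the form $S(N;\alpha,\frac1{2M},\pm\gamma')$.

By Lemma~\ref{l:smooth}, we can compute $\Theta(Y;\frac1{2M},\gamma')$ with an error
$O(\sqrt N)=O(s^2\sqrt{MX})$. Since $M\ge X^{10}$, Lemma~\ref{l:chirp} then gives
$\Theta(X;0,\gamma)$ with an error $O(s^2\sqrt X)$. As in the proof of
Theorem~\ref{t:cubic}, this determines $\sgp(\ba)$.
\end{proof}

\section{Zeta sums and monomial sums}\label{s:zeta}

\subsection{Proof of Theorem~\ref{t:zeta}}
We reduce from Proposition~\ref{p:small} with $\delta=1/2$. Let
$(N,\alpha,\beta,\gamma)$ be an input, where we may assume that $N$ is large.
Negating all three coefficients conjugates the sum, so we may assume $\gamma<0$.
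Adding an integer to $\beta$, we may also assume $1\le\beta<2$. Put
\[
V=\left\lfloor\frac{2\beta}{3|\gamma|}\right\rfloor,\qquad\text{so that}\quad
\tfrac12N^{5/2}\le V\le2N^3.
\]
Let $\tau$ be the rational number in $[2\beta V^2,\,2\beta V^2+V)$ for which
$\tau/V+\alpha$ is an integer. Let $t$ be an integer with
$2\pi\tau\le t\le2\pi\tau+2$. Then
\[
-\frac\tau V\equiv\alpha\pmod1,\qquad
\frac{\tau}{2V^2}=\beta+O(V^{-1}),\qquad
-\frac{\tau}{3V^3}=\gamma+O(V^{-2}).
\]
For $1\le n\le N$, Taylor's formula gives
\begin{align*}
-\frac t{2\pi}\log\Bigl(1+\frac nV\Bigr)
&\,=\,-\frac{\tau n}{V}+\frac{\tau n^2}{2V^2}-\frac{\tau n^3}{3V^3}
+O\Bigl(\frac NV+\frac{N^4}{V^2}\Bigr)\\
&\,\equiv\,\alpha n+\beta n^2+\gamma n^3+O(N^2/V)\pmod1.
\end{align*}
Also $(1+n/V)^{-1/2}=1+O(N/V)$. Summing over $n$ and using $N^3/V\ll\sqrt N$, we
obtain
\begin{equation}\label{e:block}
V^{1/2+it}\sum_{V<n\le V+N}n^{-1/2-it}\,=\,S(N;\alpha,\beta,\gamma)+O(\sqrt N).
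\end{equation}

Since $2V^2\le t/2\pi\le9V^2$ and $V+N\le\sqrt2\,V$, both $U=V$ and $U=V+N$ lie
between $\frac13\sqrt{t/2\pi}$ and $\sqrt{t/2\pi}$. Two calls to the oracle for
\ZSum{} therefore give the left side of \eqref{e:block}, with an error
\[
\ll\,V^{1/2}\,t^{-1/6}\,\ll\,V^{1/6}\,\ll\,\sqrt N.
\]
So we have computed $S(N;\alpha,\beta,\gamma)$ to within $C\sqrt N$, for a constant
$C$. \qed

\begin{proof}[Proof of Corollary~\ref{c:hurwitz}]
The sum in \eqref{e:block} equals
$\zeta(\frac12+it,V+1)-\zeta(\frac12+it,V+N+1)$, so the same reduction applies.
\end{proof}

\subsection{Proof of Theorem~\ref{t:mono}}
Given an input $(N,\alpha,\beta,\gamma)$ of \Cubic, put $V=N^{d+1}$. Let
$(\eta_1,\dots,\eta_d)=(\alpha,\beta,\gamma,0,\dots,0)$ and
$m_j=\binom djV^{d-j}$. For $j=d,d-1,\dots,1$ in this order, choose the rational
number $\theta_j\in[0,1/m_j)$ such that
\[
m_j(\theta_d+\theta_{d-1}+\dots+\theta_j)\,\equiv\,\eta_j\pmod1.
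\]
Put $\theta=\theta_1+\dots+\theta_d$. For $i<j$ we have $m_j\theta_i\ll1/V$.
Therefore the coefficient $m_j\theta$ of $n^j$ in $\theta(V+n)^d$ is congruent to
$\eta_j+O(1/V)$ modulo $1$. Hence
\[
e(-\theta V^d)\sum_{V<n\le V+N}e(\theta n^d)\,=\,S(N;\alpha,\beta,\gamma)+O(N^{d+1}/V).
\]
The error term is $O(1)$, and two oracle calls give the left side to within $O(1)$.
The result now follows from Theorem~\ref{t:cubic}, whose proof allows an error
$C\sqrt N$. \qed

\section{Final remarks}\label{s:final}

\subsection{}
The lower bounds for the sums above have a matching upper bound. Each summand can
be evaluated to polynomially many bits in polynomial time, so each sum can be
computed to that accuracy with an oracle for \SP. Our results also rule out
quantum algorithms running in time polynomial in the input length, unless
$\mathsf P^{\SP}\subseteq\mathsf{BQP}$.

\subsection{}
A sieving family depends only on $s$. So our reductions become deterministic if
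they are given polynomial advice. We do not know how to remove the advice.
Constructing a sieving family deterministically would require both large primes
and quadratic nonresidues, so a different gadget may be needed.

\subsection{}\label{ss:zeta-itself}
The proof of Theorem~\ref{t:zeta} isolates one short block of the Riemann--Siegel
sum by subtracting two truncations. The full sum has a prescribed length, so this
device is not available for it. The complexity of computing $\zeta(\frac12+it)$
with $t$ in binary remains open. What we have shown is that, unless
$\mathsf P^{\SP}=\mathsf{BPP}$, an algorithm for $\zeta$ running in time
$(\log t)^{O(1)}$ cannot also deliver all the partial sums. Our results concern the
worst case, and they do not exclude lowering the exponent of $t$.

\subsection{}
Two related problems seem to lie beyond this method. The first is the complexity of
\emph{incomplete character sums} $\sum_{n\le N}\chi(n)$, for which Hiary~\cite{H4}
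gave faster algorithms when the modulus is power-full. The second is the complexity
of \emph{complete cubic sums} modulo one large prime, where the Chinese Remainder
Theorem offers no help.

\end{document}
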